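# Controllability implies mixing uniformly in the viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the undamped 2D Navier–Stokes system in a simply connected domain, with the normal velocity and the vorticity prescribed on the boundary. An arbitrarily weak Gaussian noise is added to the normal velocity on an arbitrarily short arc. If vorticity is fed only through that arc, the flow is exponentially mixing at a rate independent of the viscosity $\nu\ll1$. It follows that the Euler flow is exponentially mixing, and that its stationary measure is the limit of the viscous ones. For arbitrary boundary data, the mixing time is at most a power of $\log(1/\nu)$. The main tool is a boundary feedback whose cost does not depend on $\nu$.

## 0 Introduction

Shirikyan [Sh21] showed that approximate controllability and local stabilisability imply exponential mixing, and applied this principle to the Navier–Stokes system with a boundary noise. In that application both properties come from the viscous term. The first uses the decay of free solutions over times of order $1/\nu$, and the second uses a parabolic observability inequality. The resulting rate degenerates as $\nu\to0$, which is the regime relevant to turbulence, and gives no information on the inviscid limit of the stationary measures. In this paper both properties are derived from the transport term.

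Let $D\subset\mathbb R^2$ be a bounded simply connected domain with smooth boundary. We write the Navier–Stokes system in terms of the vorticity:

$$\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=\nabla^\perp\psi,\qquad \Delta\psi=\omega, \tag{0.1}$$

$$\psi|_{\partial D}=g,\qquad \omega|_{\partial D}=\zeta. \tag{0.2}$$

The function $g$ prescribes the normal velocity. For $g=\zeta=0$, (0.2) is Lions' slip condition. Its inviscid counterpart, in which $\zeta$ is imposed only where the fluid enters, is Yudovich's through-flow problem [Yu64].

For the moment, let $g=a+\eta$, where $a$ and $\zeta$ are arbitrary smooth functions on $\partial D$. The noise $\eta$ is Gaussian, is supported in an open arc $\Gamma$, and is independent on consecutive unit time intervals. Its spatial spectrum decays at most polynomially, and its amplitude may be as small as one likes. The precise hypothesis, which also allows time-dependent and random $a$ and $\zeta$, is given in Section 3.1.

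**Main Theorem.** *For any $M\ge\|\zeta\|_\infty$ there are positive numbers $\nu_0,\gamma,C$ with the following property. For $0<\nu\le\nu_0$ there is a measure $\mu_\nu$ such that every solution with $\|\omega(0)\|_\infty\le M$ satisfies*

$$\|\mathcal D(\omega(k))-\mu_\nu\|_L^*\le Ce^{-\gamma_\nu k},\qquad k\ge0.$$

*Here the dual-Lipschitz metric is taken over $H^{-1}(D)$, and the rate is as follows.*

**(a)** *If $\operatorname{supp}\zeta\subset\Gamma$, then $\gamma_\nu=\gamma$. The same estimate holds for the Euler flow, and $\mu_\nu$ converges to its unique stationary measure as $\nu\to0$.*

**(b)** *In general, $\gamma_\nu=(\log(1/\nu))^{-C}$.*

Nothing is assumed about the stability of the flow with $\eta=0$. Some exchange of fluid through the boundary is needed: in a disc with $g=\zeta=0$, radial solutions obey the heat equation and relax at a rate of order $\nu$.

The result has three limitations. It does not cover the no-slip walls and bounded noise of [Sh21]. I do not know whether the logarithm in (b) can be removed. Finally, the constants involve probabilities of rare events, and their independence of $\nu$ is all that is claimed about them.

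The proof runs as follows. Occasionally the noise creates a strong potential flow that sweeps the domain. This does not erase the past, because the outgoing vorticity deflects the incoming fluid through the Biot–Savart law. We construct a feedback on $\Gamma$ that almost cancels this upstream influence. During a sweep, it reduces the distance between two solutions by a factor $e^{-s}$ at a relative cost $e^{Bs}$, with $B$ independent of $\nu$. A sweep can therefore take a small distance $d$ to $d^{1+c}$. Between sweeps, distances grow by at most a power of $1/\nu$ per unit time, so the sweeps prevail once $d$ is below a large power of $\nu$. This level is reached after a bounded number of consecutive sweeps in case (a), and after $O(\log\log(1/\nu))$ of them in case (b).

For a fixed viscosity, mixing is known for many kinds of noise. We refer to the book [KS12], to [HM06, KNS20] for noise acting on a few Fourier modes, and to [Sh15, Sh21, LXZ26] for noise localised in space. The dependence on a small viscosity is understood for Galerkin truncations [BL21] and for the Burgers equation, whose flow contracts $L^1$ [Bo13]. The recent paper [BFZ26] proves mixing for the Euler equations with a linear damping. I am not aware of a published viscosity-independent rate for the undamped Navier–Stokes system, or of a mixing result for the undamped Euler equations.

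Several ingredients are borrowed. Sweeping by a potential flow is Coron's return method [Co96], and the combination of transport with a small viscosity in control problems goes back to [CG05]. Our stability estimate is a weighted dual form of the BV bound in [BLN79], combined with Yudovich's logarithmic argument [Yu63]. The feedback uses a Cauchy kernel with a holomorphic weight, a device due to Carleman. The probabilistic scheme follows [HMS11, BKS20].

Section 1 contains a criterion for mixing with an explicit rate. In Section 2 we prove stability estimates for (0.1), (0.2) and construct the inviscid limit. The feedback and the main result are the subject of Section 3. Auxiliary constructions are collected in the Appendix.

### Notation

We write $\nabla^\perp=(-\partial_2,\partial_1)$, $n$ for the outward normal, $(\cdot,\cdot)$ for the scalar product in $L^2(D)$, and $|g|_3$ for the norm in $C^3(\partial D)$. The Dirichlet heat semigroup is denoted by $P_t$. We set $\mathsf K\omega=\nabla^\perp\Delta^{-1}\omega$, where $\Delta$ is the Dirichlet Laplacian, and $\mathsf Hg=\nabla^\perp\tilde g$, where $\tilde g$ is the harmonic extension of $g$. Thus $u=\mathsf K\omega+\mathsf Hg$.

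The law of $\xi$ is $\mathcal D(\xi)$. The distance $\|\mu-\mu'\|_L^*$ is the supremum of $|\int f\,d\mu-\int f\,d\mu'|$ over all $f$ with $\|f\|_L:=\|f\|_\infty+\operatorname{Lip}f\le1$.

The letters $C,c$ denote positive numbers that may depend on the domain, the arcs, $M$, and the law of the noise. They never depend on $\nu$. Until Section 3.3, they are also independent of the parameters $s,L,U$.

## 1 Mixing with an explicit rate

Consider a Markov chain in a compact metric space $(X,d)$, with Markov operator $\mathfrak P$. A *coupling* for $x,x'\in X$ is a pair of random variables $(x_1,x_1')$ whose laws are the transition probabilities from $x$ and $x'$. Given $\kappa,d_*\in(0,1]$, introduce the metric

$$\varrho=\min\{1,(d/d_*)^\kappa\}.$$

We impose two conditions, in which $\beta,p\in(0,1/2]$.

**Squeezing.** If $d(x,x')<d_*$, there is a coupling such that $\mathbb E\varrho(x_1,x_1')\le(1-\beta)\varrho(x,x')$.

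**Descent.** There are radii $R_0=\infty,R_1,\dots,R_l$, with $R_l\le2^{-1/\kappa}d_*$, such that any pair with $d(x,x')\le R_i$, $i<l$, has a coupling satisfying $\mathbb P\{d(x_1,x_1')\le R_{i+1}\}\ge p$.

The next result is a version of the weak Harris theorem [HMS11]. Its point is that the rate involves neither $\kappa$ nor $d_*$.

**Theorem 1.1.** *Under these conditions, the chain has a unique stationary measure $\mu$, and for any initial law $\lambda$,*

$$\|\mathfrak P^{*k}\lambda-\mu\|_L^*\le4e^{-\sigma k/l},\qquad \sigma=\min\{\beta,p^l/2\}.$$

*Proof.* Let $[f]$ be the Lipschitz constant of $f$ with respect to $\varrho$. Since $\varrho=1$ when $d\ge d_*$, squeezing gives $[\mathfrak Pf]\le[f]$. In particular, the chain is Feller and has a stationary measure.

Let $[f]=1$. If $d(x,x')<d_*$, then $|\mathfrak P^lf(x)-\mathfrak P^lf(x')|\le(1-\beta)\varrho(x,x')$. To treat the other pairs, set

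$$m_i=\sup\{|\mathfrak P^{l-i}f(x)-\mathfrak P^{l-i}f(x')|:d(x,x')\le R_i\}.$$

Then $m_l\le1/2$ and $m_i\le pm_{i+1}+1-p$, whence $m_0\le1-p^l/2$. Thus $[\mathfrak P^lf]\le(1-\sigma)[f]$.

If $\|f\|_L\le1$, then $[f]\le2$. The oscillation of $\mathfrak P^kf$ is therefore at most $2(1-\sigma)^{\lfloor k/l\rfloor}\le4e^{-\sigma k/l}$, which implies the result. ∎

## 2 The initial-boundary value problem

### 2.1 Phase space and weighted norms

Fix $M\ge1$ and set $X=\{\omega\in L^\infty(D):\|\omega\|_\infty\le M\}$. In this section,

$$0<\nu\le1,\qquad g\in C([0,1],C^3(\partial D)),\qquad \zeta\in C^2([0,1]\times\partial D),\qquad \|\zeta\|_\infty\le M.$$

For any $\omega(0)\in X$, problem (0.1), (0.2) has a unique $X$-valued solution in $C([0,1],L^2)\cap L^2(0,1;H^1)$. Existence follows from linear theory, the maximum principle, and Schauder's theorem. Uniqueness and continuous dependence on the data follow from the $L^2$ energy estimate. The velocity satisfies $\|u\|_\infty+\|u\|_{H^1}\le C(1+|g|_3)$.

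Fix an open arc $\Gamma\subset\partial D$ and a closed arc $\Gamma'\subset\Gamma$. Lemma 4.1 provides $\hat g\in C_0^\infty(\Gamma)$, a harmonic function $\theta\in C^\infty(\overline D)$, and a number $\Theta$ such that

$$\mathsf H\hat g=\nabla\theta\ne0\ \text{ in }\overline D,\qquad \partial_n\theta>0\ \text{ on }\Gamma',\qquad 0\le\theta\le\Theta-1. \tag{2.1}$$

The field $\nabla\theta$ is the sweeping flow. Let $\varkappa$ be the curvature of $\partial D$, and let $c_0=\|\varkappa\|_\infty+\|\nabla\theta\|_\infty$. For $s\ge0$, define

$$\|f\|_{\infty,s}=\|e^{-s\theta}f\|_\infty,\qquad \mathcal N_s(\varphi)=\int_De^{s\theta}\bigl(|\nabla\varphi|+c_0(1+s)|\varphi|\bigr)dx,$$

$$\|\rho\|_{*,s}=\sup\{(\rho,\varphi):\varphi\in C_0^\infty(D),\ \mathcal N_s(\varphi)\le1\},\qquad \|\rho\|_*=\|\rho\|_{*,0}.$$

For $\rho\in L^\infty(D)$ and $\varphi\in W^{1,1}(D)$, we have

$$\|\rho\|_{*,s}\le\|\rho\|_*\le e^{\Theta s}\|\rho\|_{*,s}, \tag{2.2}$$

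$$c\|\mathsf K\rho\|_{L^2}\le\|\rho\|_*\le C\min\{\|\mathsf K\rho\|_\infty,\|\rho\|_{L^2}\}, \tag{2.3}$$

$$|(\rho,\varphi)|\le C\|\rho\|_*\|\varphi\|_{W^{1,1}}. \tag{2.4}$$

Here (2.3) follows from integration by parts and the embeddings $H_0^1\subset W_0^{1,1}\subset L^2$. To get (2.4), cut $\varphi$ off near $\partial D$ and use the trace inequality.

We endow $X$ with the metric $d(\omega,\omega')=\|\omega-\omega'\|_*$. By (2.3), it dominates the $H^{-1}$ distance, and $X$ is compact.

### 2.2 Stability estimates

The following estimate requires no condition on the sign of the normal velocity.

**Proposition 2.1.** *Let $v\in C([0,T],C^1(\overline D))$ be divergence-free, let $\Phi$ be a bounded vector field, and let $\rho\in L^2(0,T;H_0^1)$ be a bounded solution of*

$$\partial_t\rho+v\cdot\nabla\rho-\nu\Delta\rho=\operatorname{div}\Phi.$$

*If $\lambda\ge\sup|\nabla v|-s\inf(v\cdot\nabla\theta)+\nu s^2\|\nabla\theta\|_\infty^2$, then*

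$$\|\rho(t)\|_{*,s}\le e^{\lambda t}\|\rho(0)\|_{*,s}+\int_0^te^{\lambda(t-r)}\|\Phi(r)\|_{\infty,s}\,dr.$$

*Proof.* By approximation we may assume that $v$ is smooth, the error being included in $\Phi$. Let $\varphi$ solve the backward problem

$$\partial_r\varphi+v\cdot\nabla\varphi+\nu\Delta\varphi=0,\qquad \varphi|_{\partial D}=0,\qquad \varphi(t)\in C_0^\infty(D).$$

Then $\partial_r(\rho,\varphi)=-(\Phi,\nabla\varphi)$, so it suffices to show that

$$\mathcal N_s(\varphi(r))\le e^{\lambda(t-r)}\mathcal N_s(\varphi(t)),\qquad r\le t. \tag{2.5}$$

The function $q=(|\nabla\varphi|^2+\epsilon^2)^{1/2}$ satisfies

$$-\partial_rq\le v\cdot\nabla q+\nu\Delta q+|\nabla v|q.$$

On $\partial D$ we have $\nabla\varphi=n\,\partial_n\varphi$, and the equation gives $\nu\partial_n^2\varphi=-(v\cdot n+\nu\varkappa)\partial_n\varphi$. Hence

$$(v\cdot n)q+\nu\partial_nq=q^{-1}\bigl((v\cdot n)\epsilon^2-\nu\varkappa(\partial_n\varphi)^2\bigr)\quad\text{on }\partial D.$$

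Multiply the inequality for $q$ by $e^{s\theta}$, integrate by parts, and let $\epsilon\to0$. The terms containing $v\cdot n$ disappear. Since $\theta$ is harmonic, we obtain, in the sense of distributions in $r$,

$$-\frac d{dr}\int_De^{s\theta}|\nabla\varphi|\le\lambda\int_De^{s\theta}|\nabla\varphi|+\nu c_0(1+s)\int_{\partial D}e^{s\theta}|\partial_n\varphi|. \tag{2.6}$$

Let $\varphi^+$ solve the same problem with a terminal value in $C_0^\infty(D)$ that majorises $|\varphi(t)|$. By the maximum principle, $|\varphi|\le\varphi^+$, and so $|\partial_n\varphi|\le-\partial_n\varphi^+$. Therefore

$$-\frac d{dr}\int_De^{s\theta}\varphi^+\le\lambda\int_De^{s\theta}\varphi^+-\nu\int_{\partial D}e^{s\theta}|\partial_n\varphi|.$$

Adding $c_0(1+s)$ times this inequality to (2.6) cancels the boundary terms. We integrate in $r$ and let $\varphi^+(t)\to|\varphi(t)|$ in $L^1$ to get (2.5). ∎

Now let $\omega$ and $\omega'$ be $X$-valued solutions on $[0,T]$, $T\le1$, with data $(g,\zeta)$ and $(g+h,\zeta)$. We use the notation

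$$\rho=\omega'-\omega,\qquad w=\mathsf K\rho+\mathsf Hh,\qquad G=\sup_t|g|_3,\qquad \bar d=\sup_t\|\rho\|_*,\qquad \bar h=\sup_t|h|_3.$$

The difference vanishes on $\partial D$ and satisfies

$$\partial_t\rho-\nu\Delta\rho=-\operatorname{div}(u\rho+w\omega'). \tag{2.7}$$

**Corollary 2.2.** *There are positive numbers $\delta,U_*,s_*$ such that, for any $L\ge1$, the inequality*

$$\|\rho(t)\|_{*,s}\le e^{\lambda t}\|\rho(0)\|_{*,s}+C\int_0^te^{\lambda(t-r)}\bigl(\|w\|_{\infty,s}+e^{-L}\|\rho\|_\infty\bigr)dr \tag{2.8}$$

*holds in each of the following cases:*

**(i)** *$s=0$ and $\lambda=C(L+G)$;*

**(ii)** *$s_*\le s\le1/\nu$ and $\lambda=CL-cUs$, where $U\ge U_*$ is such that*

$$|g(t)-U\hat g|_3\le\delta U\quad\text{for }0\le t\le T. \tag{2.9}$$

*Proof.* Let $v=\mathsf KP_{e^{-2L}}\omega+\mathsf Hg$. By Lemma 4.2, $\|u-v\|_\infty\le Ce^{-L}$ and $\|\nabla v\|_\infty\le C(L+G)$. Proposition 2.1 with $\Phi=(v-u)\rho-w\omega'$ gives (i).

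Under (2.9), we have $G\le CU$ and

$$v\cdot\nabla\theta\ge U\min|\nabla\theta|^2-C\delta U-C\ge3cU$$

for small $\delta$ and large $U$. Since $\nu s\le1$, the lower bound for $\lambda$ in Proposition 2.1 is at most $CL+CU+Cs-3cUs$. This gives (ii) for large $s_*$ and $U_*$. ∎

**Proposition 2.3.** *We have*

$$\int_0^T\|\rho\|_\infty\,dt\le C\nu^{-1}(1+G)(\bar d+\bar h), \tag{2.10}$$

$$\bar d\le(\nu^{-1}e^{1+G})^C\bigl(\|\rho(0)\|_*+\bar h\bigr). \tag{2.11}$$

*Proof.* Duhamel's formula for (2.7) and the bounds (4.1), (4.2) give, for $t>t_0$,

$$\|\rho(t)\|_\infty\le\frac{C\bar d}{\sqrt{\nu(t-t_0)}}+C\int_{t_0}^t\frac{(1+G)\|\rho(r)\|_\infty+\bar h}{\sqrt{\nu(t-r)}}\,dr.$$

Integrate over an interval of length at most $c\nu(1+G)^{-2}$ starting at $t_0$. For small $c$, the term with $\|\rho\|_\infty$ on the right is absorbed. The integral of $\|\rho\|_\infty$ over that interval is then at most $C(1+G)^{-1}(\bar d+\bar h)$. Summation gives (2.10).

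Next, combine Corollary 2.2(i), inequality (4.4), Gronwall's lemma, and (2.10). For $L\ge1+G$, we get

$$\bar d\le e^{C_1LT}\Bigl(\|\rho(0)\|_*+C\bar h+Ce^{-L}\nu^{-1}(1+G)(\bar d+\bar h)\Bigr).$$

Let $T\le1/(2C_1)$ and $L=C_2(1+G+\log(1/\nu))$. If $C_2$ is large, the coefficient of $\bar d$ on the right is at most $1/2$. This proves (2.11) for such $T$. The general case takes a bounded number of iterations. ∎

### 2.3 The Euler flow

Uniqueness for the Euler equations with inflow and bounded vorticity is known under sign conditions on the normal velocity [NS21]. Our noise does not respect such conditions, so we prove what is needed directly.

**Proposition 2.4.** *Fix $g$ and $\zeta$, and suppose that $\omega^\nu(0)\to\omega_0$ in $X$ as $\nu\to0$. Then the solutions $\omega^\nu$ converge in $C([0,1],X)$ to a weak solution of the Euler equations that depends only on $(\omega_0,g,\zeta)$.*

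*Proof.* The derivatives $\partial_t\omega^\nu$ are bounded in $H^{-2}$, so the family is relatively compact. Let $\omega,\omega'$ be two limit points, with velocities $u,u'$. The velocities converge uniformly along the corresponding sequences, so both limits solve the Euler equations.

Given $L\ge1+G$, use Lemma 4.2 to choose a smooth divergence-free field $v$ with $\|u-v\|_\infty\le Ce^{-L}$ and $\|\nabla v\|_\infty\le CL$. Let $\Omega^\nu$ solve the linear problem with drift $v$, viscosity $\nu$, and data $\omega_0,\zeta$. For a smooth drift, it is classical that $\Omega^\nu$ converges as $\nu\to0$ to the unique solution $\Omega$ of the transport equation that equals $\zeta$ on the inflow boundary [Ba70, BLN79]. Bounded initial data reduce to smooth ones by the $L^1$ contraction.

Apply Proposition 2.1 with $s=0$ to $\omega^\nu-\Omega^\nu$, for which $\Phi=(v-u^\nu)\omega^\nu$. Pass to the limit along each of the two sequences and add the results. Using (4.4), we find that $\rho=\omega'-\omega$ satisfies

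$$\|\rho(t)\|_*\le C\int_0^te^{CL(t-r)}\bigl(L\|\rho(r)\|_*+e^{-L}\bigr)dr.$$

Hence $\|\rho(t)\|_*\le Ce^{(C_1t-1)L}$. Letting $L\to\infty$ shows that $\omega=\omega'$ for $t\le1/(2C_1)$, and the argument can be repeated from that time. It also applies to two different families of initial data converging to $\omega_0$. ∎

We call this limit the *Euler flow*. The proposition implies that it is continuous in $\omega_0$.

## 3 Exponential mixing uniformly in the viscosity

### 3.1 Main result

For $t\in[k-1,k)$, let

$$g(t)=(a_k+\eta_k)(t-k+1),\qquad \zeta(t)=\zeta_k(t-k+1),$$

where the triples $(a_k,\zeta_k,\eta_k)$ are i.i.d. and satisfy the following hypothesis.

**Structure of the noise.** *The pair $(a_k,\zeta_k)$, which may be deterministic, is independent of $\eta_k$. It takes values in $C([0,1],C^3(\partial D))\times C^2([0,1]\times\partial D)$, with $|a_k(t)|_3\le M$ and $\|\zeta_k\|_\infty\le M$. Furthermore,*

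$$\eta_k(t)=\sum_{j\ge1}b_j\bigl(\xi_{jk}+W_{jk}(t)\bigr)e_j,\qquad b_j>0,\qquad \sum_jb_j^2<\infty.$$

*Here $\{e_j\}$ is an orthonormal basis of $H_0^4(\Gamma)\subset C^3(\partial D)$, and the standard normal variables $\xi_{jk}$ and Brownian motions $W_{jk}$ are all independent. For some integer $m\ge3$,*

$$\|h\|_{\mathcal H}^2:=\sum_jb_j^{-2}(h,e_j)_{H_0^4}^2\le C\|h\|_{C^m}^2\quad\text{for }h\in C_0^\infty(\Gamma). \tag{3.1}$$

For example, (3.1) holds if the $e_j$ are the eigenfunctions of $\partial^8$ on $\Gamma$ with clamped ends and $b_j\ge cj^{-r}$ for some $r$. The values $\omega(k)$ form a Markov chain in $(X,d)$. For $\nu=0$, the chain is defined by the Euler flow.

**Theorem 3.1.** *There are $\nu_0,C>0$ such that, for $0<\nu\le\nu_0$, the chain has a unique stationary measure $\mu_\nu$, and for any initial law on $X$,*

$$\|\mathcal D(\omega(k))-\mu_\nu\|_L^*\le4e^{-\gamma_\nu k},\qquad k\ge0, \tag{3.2}$$

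*with $\gamma_\nu=(\log(1/\nu))^{-C}$.*

*Suppose, in addition, that $\zeta_k$ vanishes outside $[0,1]\times\Gamma'$ for a fixed closed arc $\Gamma'\subset\Gamma$. Then these assertions hold for $0\le\nu\le\nu_0$ with a rate $\gamma>0$ independent of $\nu$, and $\mu_\nu\to\mu_0$ weakly as $\nu\to0$.*

The Main Theorem follows from this result and (2.3), after increasing $M$ if necessary.

### 3.2 Stabilisation during a sweep

The next statement is deterministic. We keep the notation of Section 2.2.

**Proposition 3.2.** *There are $B\ge1$ and $U_0$ such that, for any $U\ge U_0$, one can find $s_0$ with the following property. Let $s\in[s_0,1/\nu]$ be an integer, let $\omega(0),\omega'(0)\in X$, and set*

$$d_0=\|\rho(0)\|_*,\qquad E=\begin{cases}d_0&\text{if }e^s\ge1/\nu,\\ d_0+e^{-2Bs}&\text{otherwise.}\end{cases}$$

*There is a continuous piecewise affine control $h:[0,1]\to C_0^\infty(\Gamma)$ with $h(0)=0$, depending measurably and without anticipation on $(g,\zeta)$, such that (2.9) implies*

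$$\bar d+\bar h+\operatorname*{ess\,sup}_{[0,T]}\|\dot h\|_{\mathcal H}\le e^{Bs}E. \tag{3.3}$$

*If (2.9) holds with $T=1$, then also*

$$\|\rho(1)\|_*\le e^{-s}E. \tag{3.4}$$

*Proof.* We take $s_0\ge s_*$ so large that $1+G\le e^s$ under (2.9).

*Step 1: The feedback.* Let $\mathsf F=\mathsf F_s$ be the operator of Proposition 4.3. Given an integer $N$, set $t_j=j/N$. We define $h$ and $\omega'$ successively on the intervals $[t_j,t_{j+1}]$, requiring $h$ to be affine there with

$$h(0)=0,\qquad h(t_{j+1})=\mathsf F\rho(t_j).$$

By (4.6), (2.4), and (3.1),

$$\bar h\le e^{Cs}\bar d,\qquad \|\dot h\|_{\mathcal H}\le Ne^{Cs}\bar d.$$

If $\varphi\in C^3(\overline D)$ vanishes on $\partial D$, then (2.7) gives

$$\partial_t(\rho,\varphi)=(\rho,u\cdot\nabla\varphi+\nu\Delta\varphi)+(w\omega',\nabla\varphi).$$

By (2.3) and (2.4), the right-hand side is bounded by $C(1+G)(\bar d+\bar h)\|\varphi\|_{C^3}$. Together with (4.6), this yields $|\partial_t\mathsf F\rho|_3\le e^{Cs}\bar d$.

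For $t\ge t_1$, the value $h(t)$ is a convex combination of two values of $\mathsf F\rho$ at times in $[t-2/N,t]$. The remaining interval has length $1/N$. Therefore

$$\int_0^T|h-\mathsf F\rho|_3\,dt\le N^{-1}e^{C_1s}\bar d.$$

Set $A=2\Theta+2$ and $N=\lceil e^{(C_1+A+1)s}\rceil$. Then

$$\int_0^T|h-\mathsf F\rho|_3\,dt\le e^{-(A+1)s}\bar d,\qquad \bar d+\bar h+\|\dot h\|_{\mathcal H}\le e^{B_0s}\bar d, \tag{3.5}$$

where $B_0\ge A$ does not depend on $U$. We fix $B=B_0+\Theta+1$ and $L=4Bs$.

*Step 2: Decay.* By (4.5),

$$\|w\|_{\infty,s}\le C\bigl((L+s)\|\rho\|_{*,s}+e^{-L}\|\rho\|_\infty+|h-\mathsf F\rho|_3\bigr).$$

Substitute this into (2.8), in case (ii), and apply Gronwall's lemma. The resulting exponent is $C(L+s)-cUs$. Since $L=4Bs$, we can choose $U_0$ so that it is at most $-As$. Using (3.5), we obtain

$$\|\rho(t)\|_{*,s}\le e^{-Ast}d_0+Ce^{-(A+1)s}\bar d+Ce^{-4Bs}\int_0^T\|\rho\|_\infty\,dt.$$

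If $e^s<1/\nu$, we bound the last integral by $2M$. If $e^s\ge1/\nu$, then (2.10) and (3.5) bound it by $Ce^{(B_0+2)s}\bar d$. In both cases, for large $s_0$,

$$\|\rho(t)\|_{*,s}\le e^{-Ast}E+e^{-As}\bar d.$$

By (2.2), it follows that $\bar d\le2e^{\Theta s}E$. Together with (3.5), this proves (3.3). If $T=1$, then

$$\|\rho(1)\|_*\le e^{(\Theta-A)s}(E+\bar d)\le3e^{-2s}E\le e^{-s}E.\qquad∎$$

### 3.3 Proof of Theorem 3.1

We verify the conditions of Theorem 1.1. Write $\Lambda=\log(1/\nu)$, omit the index $k$ from the noise, and set $W(t)=\eta(t)-\eta(0)$. The number $\nu_0$ is chosen after all the other constants.

*Step 1: A coupling.* Given $U$ with $\delta U>M+2$, define a stopping time $\tau$ as follows. If $|\eta(0)-U\hat g|_3>1$, set $\tau=0$. Otherwise, set

$$\tau=1\wedge\inf\{t:|g(t)-U\hat g|_3\ge\delta U\}.$$

By (3.1), $\hat g$ lies in the Cameron–Martin space of $\eta(0)$, so $p_0:=\mathbb P\{\tau>0\}>0$. Since $W$ is independent of $\eta(0)$, we can fix $U\ge U_0$ so large that

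$$\mathbb P\{\tau<1\mid\tau>0\}\le\mathbb P\Bigl\{\sup_t|W(t)|_3\ge\delta U-M-1\Bigr\}\le\frac1{4B+2}. \tag{3.6}$$

Given two initial states and an integer $s\in[s_0,1/\nu]$, take the control of Proposition 3.2 and freeze it at time $\tau$. Let $\omega'$ be driven by $\eta+h(\cdot\wedge\tau)$, and set $d_1=\|\omega'(1)-\omega(1)\|_*$.

Conditionally on $(a,\zeta,\eta(0))$, the shift is adapted to $W$. By (3.3), its derivative is bounded in $\mathcal H$ by $e^{Bs}E$. Girsanov's theorem and Pinsker's inequality show that the laws of the original and shifted noises differ by at most $e^{Bs}E$ in total variation. Taking a maximal coupling of these laws, we obtain a coupling $(x_1,x_1')$ for the initial states such that

$$\mathbb P\{(x_1,x_1')\ne(\omega(1),\omega'(1))\}\le e^{Bs}E. \tag{3.7}$$

*Step 2: Squeezing.* Take $s=\lceil Q\Lambda\rceil$, where $Q\ge1$ is chosen below. For small $\nu$ this value is admissible, and $E=d_0$.

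If $\tau=1$, we estimate $d_1$ by (3.4). If $\tau=0$, we use (2.11). In the remaining case, we use (3.3) on $[0,\tau]$ and (2.11) on $[\tau,1]$. Altogether, $d_1\le e^{\Lambda Y}d_0$, where

$$Y=C(1+G)+2BQ\,\mathbf 1_{\{0<\tau<1\}}-Q\,\mathbf 1_{\{\tau=1\}},\qquad G=\sup_{[0,1]}|g|_3.$$

By (3.6), $\mathbb EY\le C-Qp_0/2$. Fix $Q$ so that this is negative. The variable $Y$ does not depend on $\nu$, and it has all exponential moments by Fernique's theorem. Hence there are $\varepsilon\in(0,1]$ and $\beta\in(0,1/2)$, independent of $\nu$, such that $\mathbb Ee^{\varepsilon Y}\le1-2\beta$.

Set $\kappa=\varepsilon/\Lambda$ and $d_*=\beta e^{-Bs}$. If $d_0<d_*$, then (3.7) gives

$$\mathbb E\varrho(x_1,x_1')\le(1-2\beta)(d_0/d_*)^\kappa+\beta\,d_0/d_*\le(1-\beta)(d_0/d_*)^\kappa.$$

This is the squeezing property. Note also that, for some $Q_1$ independent of $\nu$,

$$2^{-1/\kappa}d_*\ge e^{-Q_1\Lambda}. \tag{3.8}$$

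*Step 3: Descent from a small distance.* Let $s_1\ge\max\{s_0,8B\}$ be an integer such that $2e^{-Bs_1}\le p_0/4$. Define

$$s_{i+1}=\Bigl\lfloor\Bigl(1+\frac1{4B}\Bigr)s_i\Bigr\rfloor,\qquad R_i=e^{-2Bs_i},\qquad i\ge1.$$

Let $l$ be the first index for which $2Bs_l\ge Q_1\Lambda$. Then $R_l\le2^{-1/\kappa}d_*$ by (3.8), and $s_i\le1/\nu$ for $i<l$ when $\nu$ is small. Since $s_{i+1}\ge(1+\frac1{8B})s_i$, we have

$$l\le C\log(2+\Lambda/s_1). \tag{3.9}$$

Suppose that $d_0\le R_i$ with $1\le i<l$, and apply Step 1 with $s=s_i$. Then $E\le2R_i$. On the event $\{\tau=1\}$, whose probability is at least $p_0/2$, inequality (3.4) gives

$$d_1\le2e^{-(2B+1)s_i}\le R_{i+1}.$$

The right-hand side of (3.7) is at most $2e^{-Bs_i}\le p_0/4$. Thus the passage from $R_i$ to $R_{i+1}$ has probability at least $p_0/4$.

It remains to pass from $R_0=\infty$ to $R_1$. For this we drive both solutions by the same noise and use the events

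$$\mathcal E_V=\Bigl\{\sup_t|g(t)-V\hat g|_3\le M+2\Bigr\},\qquad V>0,$$

all of which have positive probability.

*Step 4: General data.* Fix $s_1$ independent of $\nu$. On $\mathcal E_V$ with a large $V$, apply Corollary 2.2(ii) with $h=0$, $L=1$, $s=s_*$, and $V$ in place of $U$. Since $w$ and $\rho$ are bounded, we get

$$d_1\le C(e^\lambda+|\lambda|^{-1}),\qquad \lambda=C-cVs_*.$$

This is at most $R_1$ if $V$ is large enough. So the descent property holds with $p$ independent of $\nu$, and $l\le C\log\Lambda$ by (3.9). Theorem 1.1 gives (3.2) with $\gamma_\nu=\Lambda^{-C}$.

*Step 5: Localised vorticity.* Suppose now that $\zeta$ vanishes outside $\Gamma'$. Let $\phi=\phi_1+\phi_2$, where both terms are smooth and are chosen as follows. The function $\phi_1$ is positive in $D$, with $\phi_1=0$ and $\partial_n\phi_1<0$ on $\partial D$. The function $\phi_2$ is non-negative on $\mathbb R^2$ and vanishes exactly on $\Gamma'$.

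The zero set of $\phi$ in $\overline D$ is $\Gamma'$, and $\nabla\theta\cdot\nabla\phi<0$ there by (2.1). Hence $\nabla\theta\cdot\nabla\phi\le-c$ on $\{\phi\le\phi_0\}$ for some $\phi_0>0$.

On $\mathcal E_V$ we have $\|u-V\nabla\theta\|_\infty\le C$, with $C$ independent of $V$. Writing $\mathcal L=\partial_t+u\cdot\nabla-\nu\Delta$, we compute

$$\nu\mathcal Le^{(\theta-\Theta t)/\nu}=\bigl(u\cdot\nabla\theta-\Theta-|\nabla\theta|^2\bigr)e^{(\theta-\Theta t)/\nu},$$

$$\nu\mathcal Le^{-\phi/\nu}=\bigl(-u\cdot\nabla\phi-|\nabla\phi|^2+\nu\Delta\phi\bigr)e^{-\phi/\nu}.$$

Fix $V$ so large that the first expression is non-negative in $D$ and the second is non-negative on $\{\phi\le\phi_0\}$. Elsewhere, $\mathcal Le^{-\phi/\nu}\ge-\nu$ for small $\nu$. The comparison principle now gives

$$|\omega(t,x)|\le M\bigl(e^{(\theta(x)-\Theta t)/\nu}+e^{-\phi(x)/\nu}+\nu t\bigr).$$

Since $\theta\le\Theta-1$ and $\phi\ge c\operatorname{dist}(\cdot,\partial D)$, we conclude that $\|\omega(1)\|_{L^2}\le C\nu^{1/2}$. The same holds for $\omega'$, so $d_1\le C\nu^{1/2}$ by (2.3).

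We may therefore take $s_1=\lfloor\Lambda/(8B)\rfloor$, for which $R_1\ge\nu^{1/4}$. By (3.9), $l$ is then bounded independently of $\nu$. Theorem 1.1 gives (3.2) with a fixed rate $\gamma$.

*Step 6: The inviscid limit.* We remain in the setting of Step 5. Let $\mathfrak P_\nu$ be the Markov operator, and let $\|f\|_L\le1$. By Proposition 2.4 and dominated convergence, $\mathfrak P_\nu^kf\to\mathfrak P_0^kf$ pointwise for every $k$.

The proof of Theorem 1.1 bounds the oscillation of $\mathfrak P_\nu^kf$ by $4e^{-\gamma k}$, so the same bound holds for $\nu=0$. The Euler chain is Feller on a compact space. It thus has a unique stationary measure $\mu_0$, which satisfies (3.2). Finally,

$$\Bigl|\int f\,d\mu_\nu-\int f\,d\mu_0\Bigr|\le8e^{-\gamma k}+|\mathfrak P_\nu^kf(0)-\mathfrak P_0^kf(0)|.$$

Letting $\nu\to0$ and then $k\to\infty$ completes the proof. ∎

## 4 Appendix

### 4.1 The sweeping flow

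Potential flows without stagnation points are used in [Co96]. We also need the complex potential to be injective.

**Lemma 4.1.** *There is a function $F=\theta+i\alpha\in C^\infty(\overline D)$, holomorphic in $D$ and with $0\le\alpha\le1$, that maps $\overline D$ diffeomorphically onto its image. Moreover, $\hat g=-\alpha|_{\partial D}$ belongs to $C_0^\infty(\Gamma)$, and (2.1) holds.*

*Proof.* Choose a non-negative $\alpha_0\in C_0^\infty(\Gamma)$ that is positive exactly on an open arc. Along that arc, traversed anticlockwise, let its derivative be positive until $\alpha_0$ reaches $1$ and negative afterwards. We arrange that $\Gamma'$ lies in the part where the derivative is positive.

Let $\alpha$ be the harmonic extension of $\alpha_0$, and choose $\theta$ so that $F$ is holomorphic and $\min\theta=0$. The Cauchy–Riemann equations give $\mathsf H\hat g=\nabla\theta$ and $\partial_n\theta>0$ on $\Gamma'$.

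By Hopf's lemma, $\partial_n\alpha\ne0$ where $\alpha_0$ equals $0$ or $1$. Hence $F'\ne0$ on $\partial D$, and $\theta$ is strictly monotone on the arc $\{\alpha_0=0\}$.

For $0<y<1$, exactly two points of $\partial D$ are mapped to the line $\operatorname{Im}z=y$. If their images coincided, then $F(\partial D)$ would have winding number zero about every other point of that line. By the argument principle, the open set $F(D)$ would miss the line. This is impossible, since $\alpha$ takes the value $y$ in $D$.

Thus $F(\partial D)$ is a simple curve. The argument principle now shows that $F$ is injective on $\overline D$ and that $F'\ne0$ in $D$. ∎

### 4.2 Heat kernel estimates

For $0<t\le1$, $i\le2$, and $j\le1$, the kernel of $P_t$ satisfies

$$|\nabla_x^i\nabla_y^jp_t(x,y)|\le Ct^{-1-(i+j)/2}e^{-c|x-y|^2/t}. \tag{4.1}$$

For $j=0$, see [LSU68, Chapter IV, §16]. The case $j=1$ follows by symmetry and the semigroup property. For $t\ge1$, these derivatives decay exponentially in $t$.

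The functions $\nabla_x^ip_t(x,\cdot)$ vanish on $\partial D$, and $\theta$ is Lipschitz. If $t\le(1+s)^{-2}$, then (4.1) shows that their $\mathcal N_s$-norms are at most $Ce^{s\theta(x)}t^{-(i+1)/2}$. Thus, for such $t$,

$$\|\nabla^iP_t\rho\|_{\infty,s}\le C\min\bigl\{t^{-(i+1)/2}\|\rho\|_{*,s},\ t^{-i/2}\|\rho\|_\infty\bigr\}. \tag{4.2}$$

**Lemma 4.2.** *For $L\ge1$ and $\rho\in L^\infty(D)$,*

$$\|\mathsf K\rho-\mathsf KP_{e^{-2L}}\rho\|_\infty\le Ce^{-L}\|\rho\|_\infty,\qquad \|\nabla\mathsf KP_{e^{-2L}}\rho\|_\infty\le CL\|\rho\|_\infty, \tag{4.3}$$

$$\|\mathsf K\rho\|_\infty\le C\bigl(L\|\rho\|_*+e^{-L}\|\rho\|_\infty\bigr). \tag{4.4}$$

*Proof.* Write $\mathsf KP_r\rho=-\int_r^\infty\nabla^\perp P_t\rho\,dt$, split the integral at $e^{-2L}$ and $1$, and use (4.2) with $s=0$. ∎

### 4.3 A weighted Biot–Savart law

Passing from (4.4) to weighted norms would cost a factor $e^{\Theta s}$. A suitable normal velocity on $\Gamma$ reduces this loss to one that is linear in $s$, which a strong sweep can absorb.

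**Proposition 4.3.** *For every integer $s\ge1$, there is a linear operator $\mathsf F_s:L^\infty(D)\to C_0^\infty(\Gamma)$ such that, for all $L\ge1$,*

$$\|\mathsf K\rho+\mathsf H\mathsf F_s\rho\|_{\infty,s}\le C\bigl((L+s)\|\rho\|_{*,s}+e^{-L}\|\rho\|_\infty\bigr). \tag{4.5}$$

*It has the form $(\mathsf F_s\rho)(\sigma)=(\rho,k_\sigma)$, $\sigma\in\partial D$, where*

$$k_\sigma|_{\partial D}=0,\qquad \|\partial_\sigma^jk_\sigma\|_{C^3(\overline D)}\le e^{Cs}\quad\text{for }0\le j\le m. \tag{4.6}$$

*Proof.* *Step 1: A modified Green function.* By Lemma 4.1, the function $f=e^F$ maps $\overline D$ diffeomorphically into the closed upper half-plane. It satisfies $|f|=e^\theta$ and is real on $\partial D\setminus\operatorname{supp}\hat g$. Set

$$\mathcal G_s(z,z')=\frac1{2\pi}\log\Bigl|\frac{z-z'}{z-\bar z'}\Bigr|+\frac1{2\pi}\operatorname{Re}\sum_{j=1}^s\frac1j\Bigl(\Bigl(\frac z{z'}\Bigr)^j-\Bigl(\frac z{\bar z'}\Bigr)^j\Bigr).$$

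This is the Green function of the half-plane plus a harmonic polynomial in $z$, and it vanishes for real $z$. Summing a geometric progression, we find

$$4\pi\,\partial_z\mathcal G_s(z,z')=\frac{(z/z')^s}{z-z'}-\frac{(z/\bar z')^s}{z-\bar z'}.$$

Since $|z-\bar z'|\ge|z-z'|$ and $f$ is bi-Lipschitz, it follows that

$$|\nabla_x\mathcal G_s(f(x),f(y))|\le C\,\frac{e^{s(\theta(x)-\theta(y))}}{|x-y|}. \tag{4.7}$$

*Step 2: The operator.* Let $t_s=(1+s)^{-2}$ and

$$\psi_1(x)=\int_D\mathcal G_s(f(x),f(y))(P_{t_s}\rho)(y)\,dy,\qquad h_1=\psi_1|_{\partial D}.$$

By conformal invariance, $\Delta\psi_1=P_{t_s}\rho$ in $D$, so $\nabla^\perp\psi_1=\mathsf KP_{t_s}\rho+\mathsf Hh_1$. The function $h_1$ is supported in $\operatorname{supp}\hat g$. Inequalities (4.7) and (4.2), together with the Hölder estimate for the logarithmic potential of a bounded density, give

$$\|\nabla\psi_1\|_{\infty,s}\le Cs\|\rho\|_{*,s},\qquad \|h_1\|_{C^{1,1/2}}\le e^{Cs}\|\rho\|_{*,s}. \tag{4.8}$$

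Define $\mathsf F_s\rho$ as the mollification of $h_1$ along $\partial D$ at the scale $e^{-C_1s}$. If $C_1$ is large, then $\mathsf F_s\rho\in C_0^\infty(\Gamma)$, and Schauder's estimate yields

$$\|\mathsf H(\mathsf F_s\rho-h_1)\|_\infty\le C\|\mathsf F_s\rho-h_1\|_{C^{1,1/4}}\le Ce^{-C_1s/4}\|h_1\|_{C^{1,1/2}}\le\|\rho\|_{*,s}. \tag{4.9}$$

Now write

$$\mathsf K\rho+\mathsf H\mathsf F_s\rho=-\int_0^{t_s}\nabla^\perp P_t\rho\,dt+\nabla^\perp\psi_1+\mathsf H(\mathsf F_s\rho-h_1).$$

We split the integral at $\min\{t_s,e^{-2L}\}$ and use (4.2). Its weighted norm is then at most $C(L\|\rho\|_{*,s}+e^{-L}\|\rho\|_\infty)$. Together with (4.8) and (4.9), this proves (4.5).

Finally, $k_\sigma$ is the mollification in $\sigma$ of $P_{t_s}\mathcal G_s(f(\sigma),f(\cdot))$. The function to which $P_{t_s}$ is applied has $L^2$ norm at most $e^{Cs}$. The norm of $P_{t_s}:L^2\to C^3$ is polynomial in $s$, and each derivative in $\sigma$ costs a factor $Ce^{C_1s}$. This gives (4.6). ∎
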